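# CR manifolds all of whose chains are closed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the strictly pseudoconvex CR manifolds all of whose chains are closed. They are the free finite quotients of the sphere, and the quotients of the Heisenberg group by discrete groups of rigid motions that act freely and contain a nontrivial vertical translation. This holds in every dimension, with no assumption of compactness, symmetry, embeddability or bounded periods. The main step is local: if the chains whose directions are near one contact direction are closed, then the CR curvature vanishes near its base point. Consequently, a smooth strictly pseudoconvex hypersurface in $\mathbb C^{n+1}$ whose chains bound stationary discs is spherical. This was known for $n=1$.

## 1. Introduction

Throughout, $M$ is a connected, $C^\infty$, strictly pseudoconvex CR manifold of dimension $2n+1\ge3$, with contact distribution $H$. It is *spherical* if it is locally CR equivalent to the unit sphere $\mathbb S\subset\mathbb C^{n+1}$.

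Chains are the geodesics of CR geometry. Exactly one chain is tangent to each line transverse to $H$, so the lifts of the chains foliate
$$Q=\mathbb PTM\setminus\mathbb PH .$$
A chain is *closed* if its leaf in $Q$ is a circle. It may cross itself in $M$.

All chains of $\mathbb S$ are closed. The CR version of the Zoll problem asks which other CR manifolds have this property. In Riemannian geometry, the round sphere has an infinite-dimensional family of deformations with all geodesics closed [Be].

### Previous results

* Castro and Montgomery [CaM] computed the chains of the left-invariant CR structures on $SU(2)$ and found non-closed chains for almost all of them.
* Maeda [Ma] solved the problem for left-invariant structures on three-dimensional Lie groups. All chains are closed only for the spherical structures on $SU(2)$, $SO(3)$ and the Heisenberg group modulo a central $\mathbb Z$.
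* Faran [Fa] proved that a real-analytic strictly pseudoconvex hypersurface is spherical if its Lewy curves, which are cut out by Segre varieties, are chains.
* Bertrand, Della Sala and Lamel [BDL] proved that a $C^{12}$ strictly pseudoconvex hypersurface in $\mathbb C^2$ is spherical if its chains are boundaries of stationary discs.

To my knowledge, the Zoll problem for chains was open outside the left-invariant case, even for small deformations of $S^3$. The stationary disc problem was likewise open in $\mathbb C^{n+1}$ for $n\ge2$.

### New results

Let $\mathcal H=\mathbb C^n\times\mathbb R$ be the Heisenberg group with its standard CR structure. Its central elements are called *vertical translations*.

**Theorem A.** *All chains of $M$ are closed if and only if $M$ is CR equivalent to one of the following:*

1. *$\mathbb S/\Gamma$, where $\Gamma\subset U(n+1)$ is finite and acts freely;*
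2. *$\mathcal H/\Gamma$, where $\Gamma\subset\mathcal H\rtimes U(n)$ is discrete, acts freely, and contains a nontrivial vertical translation.*

In particular, the standard sphere is the only simply connected example.

**Theorem B.** *Let $\ell\subset H_p$ be a real line. Suppose $\ell$ has an open neighbourhood $\mathcal N$ in $\mathbb PTM$ such that every chain tangent to a line in $\mathcal N\cap Q$ is closed. Then $M$ is spherical near $p$.*

Say that a chain *bounds* an analytic disc $f$ if $\theta\mapsto f(e^{i\theta})$ is a regular parametrization of the chain. Such a chain is closed, so Theorem B gives the following.

**Corollary C.** *Let $M\subset\mathbb C^{n+1}$, $n\ge1$, be a smooth strictly pseudoconvex hypersurface. If its chains bound stationary discs, then $M$ is spherical. The same holds if they bound arbitrary analytic discs.*

For stationary discs and $n=1$, this is the theorem of [BDL], which needs less smoothness than we assume.

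### Method

We use the key idea of Kryński and Makhmali [KM]. They treat chains in dimension three as a path geometry with two features: it carries a canonical closed 2-form $\rho$, and its torsion is the CR curvature. They use these features to recognize chains among all path geometries. We use them to control the return map of a closed chain. The underlying Cartan-geometric description is due to Čap and Žádník [CZ]. The variational nature of chains was established in [CMMM].

There are two difficulties.

First, periods need not be locally bounded. In $\mathcal H/\mathbb Z$, nearly vertical chains are arbitrarily long. Wadsley's theorem on common periods [W] therefore fails for chains, as it does for lightlike geodesic foliations [MS]. In Section 3 we use $\rho$ to prove a substitute in which the number of conjugate points replaces length.

Second, in dimension three the leading curvature term along a small chain averages to zero, so we must work to second order. Here closedness of $\rho$ supplies a conserved phase, and this phase forces the curvature to vanish.

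Small orbits have been used to prove rigidity before, in [BDL] and, for magnetic flows, in [AL].

## 2. The path geometry of chains

### 2.1. The Cartan connection

Let $G=PU(n+1,1)$ be defined by the Hermitian form $|Z'|^2-2\operatorname{Im}(\bar Z_0Z_{n+1})$ on $\mathbb C\oplus\mathbb C^n\oplus\mathbb C$. Modulo imaginary scalar matrices, each element of its Lie algebra $\mathfrak g$ is uniquely of the form
$$
\begin{pmatrix}a&-iy^*&c\\ x&B&y\\ b&ix^*&-a\end{pmatrix},
\qquad a,b,c\in\mathbb R,\quad x,y\in\mathbb C^n,\quad B\in\mathfrak u(n).
\tag{1}
$$
The entries $b,\ x,\ (a,B),\ y,\ c$ define the grading $\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$. Write $x_-\in\mathfrak g_{-1}$ and $y_+\in\mathfrak g_1$ for the elements with entries $x$ and $y$. Let $E\in\mathfrak g_{-2}$ have $b=1$, let $E'\in\mathfrak g_2$ have $c=1$, and put
$$X=E-E'.$$
Let $P$ and $G_0$ be the block upper triangular and block diagonal subgroups of $G$.

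We use the following theorem of Cartan, Tanaka and Chern–Moser; see [CM, §§4–5] and [CS, §4.2.4]. There is a canonical principal $P$-bundle $\mathcal P\to M$ with a $\mathfrak g$-valued Cartan connection $\omega$. Define its curvature by
$$\kappa_u(v,v')=d\omega(V,V')+[v,v'],\qquad v=\omega_u(V),\quad v'=\omega_u(V').$$
It vanishes if either argument lies in $\mathfrak p$, and
$$\kappa_{uh}(v,v')=\operatorname{Ad}(h^{-1})\,\kappa_u(\operatorname{Ad}(h)v,\operatorname{Ad}(h)v'),\qquad h\in P.\tag{2}$$
Its part of *degree* $l$ maps $\mathfrak g_i\times\mathfrak g_j$ to $\mathfrak g_{i+j+l}$. The curvature has the following properties.

**(K1)** $\kappa$ takes values in $\mathfrak{su}(n)\oplus\mathfrak g_1\oplus\mathfrak g_2$.

**(K2)** If $n\ge2$, the lowest possible degree is $l_0=2$, and this part is
$$(x_-,x'_-)\longmapsto R(x,x')-R(x',x)\in\mathfrak{su}(n).$$
Here $x_4^*R(x_1,x_2)x_3$ is a nonzero constant multiple of the Chern–Moser tensor. It is linear and symmetric in $x_1,x_3$, antilinear and symmetric in $x_2,x_4$, and trace-free.

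**(K3)** If $n=1$, the lowest possible degree is $l_0=4$. This part vanishes on $\mathfrak g_{-1}\times\mathfrak g_{-1}$ and is given by
$$(E,x_-)\longmapsto(q\bar x)_+,$$
where $q:\mathcal P\to\mathbb C$ is Cartan's invariant.

**(K4)** An open subset of $M$ is spherical if and only if the part of degree $l_0$ vanishes over it.

### 2.2. The closed 2-form

Split $\mathfrak g=\mathfrak h\oplus\mathfrak m$, where
$$\mathfrak h=\mathfrak g_{-2}\oplus\mathfrak g_0\oplus\mathfrak g_2=\mathfrak{sl}_2(\mathbb R)\oplus\mathfrak u(n),\qquad \mathfrak m=\mathfrak g_{-1}\oplus\mathfrak g_1 .$$
Regard $(x,y)\in\mathfrak m$ as a complex $n\times2$ matrix. A pair $(A,U)\in SL_2(\mathbb R)\times U(n)$ defines an element of $G$, with $A$ in the four corners and $U$ in the middle. It acts on $\mathfrak m$ by
$$(x,y)\longmapsto U(x,y)A^{-1}.\tag{3}$$
The subgroup $S=G_0\exp\mathfrak g_2$ consists of the pairs with $A$ upper triangular with positive diagonal. Each element of $S$ has a unique such representative.

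By [CZ, §§2.2, 2.4], $Q=\mathcal P/S$. The class of $u$ is the projection to $TM$ of the line $\omega_u^{-1}(\mathbb RE)$. The line field $\mathscr X\subset TQ$ tangent to the lifted chains is the projection of $\omega^{-1}(\mathfrak h)$. It is oriented by the condition $b>0$. Thus
$$TQ/\mathscr X=\mathcal P\times_S\mathfrak m,$$
and the vertical bundle $\mathscr V$ of $Q\to M$ corresponds to $\{x=0\}$.

By (3), the formula
$$\rho\big((x,y),(x',y')\big)=\operatorname{Re}(x^*y'-y^*x')$$
defines a 2-form on $Q$ with kernel $\mathscr X$. For $n=1$ it is, up to a constant, the form used in [KM].

Define $\lambda:\mathfrak g\to\mathbb R$ by $\lambda=\operatorname{Im}\operatorname{tr}B$, in the notation (1). It is $\operatorname{Ad}(S)$-invariant. Put $\sigma=\lambda\circ\omega$.

**Lemma 1.** *On $\mathcal P$ we have $d\sigma=(n+2)\rho$. In particular, $\rho$ is closed.*

*Proof.* By (K1), $d\sigma(V,V')=-\lambda([v,v'])$. The functional $\lambda$ vanishes on $[\mathfrak h,\mathfrak g]$, so we may take $v,v'\in\mathfrak m$.

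The first and last diagonal entries of their matrix commutator have imaginary part $\rho(v,v')$. Its middle block has trace $-2i\rho(v,v')$. Subtracting the scalar matrix $i\rho(v,v')I$ brings it to the form (1). Hence $\lambda([v,v'])=-(n+2)\rho(v,v')$. ∎

### 2.3. The Jacobi equation

For $u\in\mathcal P$, define a real-linear map $\Theta_u:\mathbb C^n\to\mathbb C^n$ by letting $\Theta_ux$ be the $y$-entry of $\kappa_u(E,x_-)$. For $n=1$ we have $\Theta_ux=q(u)\bar x$, which is the torsion in [KM].

Lift a positively parametrized leaf of $\mathscr X$ to a curve $u(t)$ in $\mathcal P$. Multiplying by a $G_0$-valued solution of a linear differential equation, we can arrange that
$$\omega(\dot u)=b(t)E+c(t)E',\qquad b>0.$$

**Lemma 2.** *In this frame, the linearized flow on $TQ/\mathscr X$ is*
$$\dot x=by,\qquad \dot y=cx+b\,\Theta_{u(t)}x.\tag{4}$$
*The operator $\Theta_u$ is symmetric for the inner product $\operatorname{Re}(x^*x')$.*

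*Proof.* Lift a variation through leaves to a map $u(t,s)$ extending $u(t)$. Put $\alpha=\omega(\partial_tu)\in\mathfrak h$ and $v=\omega(\partial_su)$. The definition of $\kappa$ gives
$$\partial_tv-\partial_s\alpha+[\alpha,v]=\kappa(\alpha,v).$$
By (3) and (K1), the $\mathfrak m$-component of this equation at $s=0$ is (4).

Since $\rho$ is closed with kernel $\mathscr X$, it is constant on any two solutions of (4). Differentiating gives $\operatorname{Re}\big(x^*\Theta x'-(\Theta x)^*x'\big)=0$. ∎

## 3. Conjugate points control the periods

Choose a positive vector field spanning $\mathscr X$, and let $\phi_t$ be its local flow. Let $W_0\subset Q$ be the interior of the union of the closed orbits. This set is open and invariant, and the flow is complete on it.

A time $t>0$ is *conjugate* for $z$ if $d\phi_t(\mathscr V_z)\cap\mathscr V_{\phi_tz}\ne0$ in $TQ/\mathscr X$. Its *multiplicity* is the dimension of this intersection, which is at most $2n$. Conjugate points do not depend on the parametrization of the orbit. List the conjugate times with multiplicity as
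$$0<\tau_1(z)\le\tau_2(z)\le\cdots,$$
with $\tau_k=\infty$ if there are fewer than $k$ of them.

By Lemma 2, the multiplicity of $L$ is the nullity of the self-adjoint Dirichlet problem on $[0,L]$ for the operator
$$x\longmapsto-\frac{d}{dt}\big(b^{-1}\dot x\big)+(c+b\Theta)x .$$
By standard Sturm theory, its $k$-th eigenvalue is positive for small $L$, strictly decreasing in $L$, and continuous in $L$ and in the coefficients (in the uniform norm). This eigenvalue vanishes exactly at $L=\tau_k$. So finiteness of $\tau_k$ is an open condition, and $\tau_k$ is continuous where it is finite.

Suppose a closed orbit has a pair of conjugate points. Translating by periods gives arbitrarily many disjoint intervals, each carrying a nonzero solution that vanishes at both ends. By the min–max principle, all $\tau_k$ are then finite at every point of that orbit. Hence
$$W_+=\{z\in W_0:\tau_1(z)<\infty\}$$
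is open and invariant, and every $\tau_k$ is finite and continuous on it.

A *period function* on an open set is a continuous function $T>0$ with $\phi_{T(z)}z=z$. It need not give the least period. By the implicit function theorem, $T$ is smooth. Differentiating the identity $\phi_{T(z)}z=z$ gives
$$d\phi_{T(z)}=\mathrm{id}\quad\text{on }T_zQ/\mathscr X_z.\tag{5}$$

**Proposition 3.** *On each connected component $W$ of $W_+$, some $\tau_k$ is a period function.*

The proof adapts the "bad set" argument of Epstein and Wadsley; see [W] and [Be, Appendix A]. We use one elementary fact.

> **(∗)** Let $f$ be a $C^1$ map of a neighbourhood of $z\in\mathbb R^d$ into $\mathbb R^d$, with $f(z)=z$ and $Df(z)=I$. Fix $j\ge1$. Then every fixed point of $f^j$ sufficiently near $z$ is fixed by $f$.

Indeed, $F=\mathrm{id}+f+\dots+f^{j-1}$ is injective near $z$, and $F(f(y))-F(y)=f^j(y)-y$.

*Proof of Proposition 3.*

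**Step 1.** *If $T$ is a period function on a connected open set $V\subset W$, then $K(z)=\{k:\tau_k(z)=T(z)\}$ is nonempty and independent of $z\in V$.*

By (5), $T(z)$ is a conjugate time of multiplicity $2n$. So $K(z)$ consists of $2n$ consecutive indices. Continuity of the adjacent $\tau_k$ gives $K(z')\subset K(z)$ for $z'$ near $z$. The two sets have the same size, so they are equal.

**Step 2.** Let $\mathcal G\subset W$ be the open invariant set of points near which a period function exists. *Any germ of a period function at a point of $\mathcal G$ extends, as some $\tau_k$, to a period function on the whole component of $\mathcal G$.*

The ratio of two period functions is continuous and rational-valued, hence locally constant. Let $T$ be a period function on a connected open set $V$. Suppose that $T'=(i/j)T$, with $i,j$ positive integers, is a period function on a nonempty open subset of $V$. We show that it is one on all of $V$.

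Consider the set of $z\in V$ such that $\phi_{T'(z)}z=z$ and $d\phi_{T'(z)}=\mathrm{id}$ on $T_zQ/\mathscr X_z$. It is nonempty and closed in $V$. At one of its points $z$, take a transversal and the Poincaré map $f$ with return time near $T'(z)$. Then $Df(z)=I$. Also $f^j=\mathrm{id}$ near $z$, because $iT$ is a period function.

By (∗), $f=\mathrm{id}$ near $z$. Its return time therefore defines a period function on a flow box, whose ratio to $T$ is the constant $i/j$. So the set is also open, and it equals $V$.

By Step 1, the given germ is some $\tau_k$. By Step 1 and the extension just proved, the set of points near which this $\tau_k$ is a period function is open and closed in $\mathcal G$. This proves Step 2.

**Step 3.** *We have $\mathcal G=W$.*

Suppose $\mathcal B=W\setminus\mathcal G$ is nonempty. The least period is lower semicontinuous, and $\mathcal B$ is locally compact. By Baire's theorem, the restriction of the least period to $\mathcal B$ has a point of continuity $z_0$.

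Identify a transversal at $z_0$ with an open subset of $\mathbb R^{4n}$, with $z_0=0$. Let $f(y)=\phi_{r(y)}y$ be the Poincaré map, where $r(0)$ is the least period of $z_0$. For small $\delta$, every $y\in\mathcal B$ with $|y|<3\delta$ has least period $r(y)$ and is fixed by $f$. We show that $f(y)=y$ whenever $|y|<\delta$. This gives $z_0\in\mathcal G$, a contradiction.

Let $|y|<\delta$ and $y\notin\mathcal B$. Let $\beta$ be the largest open ball in the transversal that is centred at $y$ and misses $\mathcal B$. Choose $z\in\partial\beta\cap\mathcal B$, so that $|z|<2\delta$. The ball $\beta$ lies in one component $\mathcal U$ of $\mathcal G$. By Step 2, some $\tau_k$ is a period function on $\mathcal U$.

The function $\tau_k$ is finite and continuous on all of $W$, including at $z$. Hence $\tau_k(z)$ is a period of $z$, say $\tau_k(z)=j\,r(z)$. It follows that $f^j=\mathrm{id}$ on $\beta$ near $z$. Therefore $Df(z)^j=I$.

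Suppose $Df(z)\ne I$. This matrix has finite order, and it has determinant one because it preserves $\rho$. So $Df(z)-I$ has rank at least two. Near $z$, the fixed points of $f$ therefore lie in a submanifold of codimension two.

Consequently, for a small flow box $V$ about $z$, the set $V\setminus\mathcal B$ is connected and dense in $V$. It meets $\beta$, so it lies in $\mathcal U$. By continuity, $\tau_k$ is a period function on $V$. This contradicts $z\in\mathcal B$.

Thus $Df(z)=I$, and (∗) gives $f=\mathrm{id}$ on $\beta$ near $z$. There $r$ defines a germ of a period function, which extends to a period function $T'$ on $\mathcal U$ by Step 2. The set $\{r=T'\}\subset\beta$ is nonempty and closed. It is also open, by local uniqueness of the return time. Hence $r(y)=T'(y)$, and $f(y)=y$.

Steps 2 and 3 prove the proposition. ∎

## 4. Small chains

Fix $u_0\in\mathcal P$ over $p$. Let $\kappa^0$ be the part of $\kappa_{u_0}$ of degree $l_0$. From now on, $R$ and $q$ denote the values at $u_0$.

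Fix a unit vector $\xi\in\mathbb C^n$, and put
$$w=\sqrt2\,\xi,\qquad g=\exp(w_+),\qquad \delta_\varepsilon=\operatorname{diag}(\varepsilon^{-1},I,\varepsilon).$$
The map $\operatorname{Ad}(\delta_\varepsilon)$ is multiplication by $\varepsilon^{-j}$ on $\mathfrak g_j$.

Let $u_\varepsilon(t)$ be the integral curve of $\omega^{-1}(X)$ with $u_\varepsilon(0)=u_0\delta_\varepsilon g$. It lies over a chain. In the frame $u_0$, the initial direction $z_\varepsilon\in Q$ of this chain is spanned by
$$\operatorname{Ad}(\delta_\varepsilon g)E\equiv\varepsilon^2E+\varepsilon w_-\pmod{\mathfrak p}.\tag{6}$$
So $z_\varepsilon$ tends to the contact line spanned by $\xi_-$ as $\varepsilon\to0$.

Along $u_\varepsilon$, equation (4) reads
$$\dot x=y,\qquad \dot y=-x+\Theta_\varepsilon(t)x,\qquad\text{where }\Theta_\varepsilon(t)=\Theta_{u_\varepsilon(t)}.\tag{7}$$
Define
$$w_t=e^{2it}w,\qquad U_t=e^{it}\big(I+(e^{2it}-1)\xi\xi^*\big).$$
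The unitary matrix $U_t$ acts by $e^{3it}$ on $\xi$ and by $e^{it}$ on the Hermitian complement $\xi^\perp$.

**Lemma 4.** *Fix $L>0$. For small $\varepsilon$, the curve $u_\varepsilon$ is defined on $[0,L]$, and the following hold.*

*(a) Uniformly on $[0,L]$ we have $\Theta_\varepsilon(t)=\varepsilon^{l_0}\big(\Theta^0(t)+o(1)\big)$, where*
$$
\Theta^0(t)x=
\begin{cases}
U_t^{-1}\big(R(w_t,U_tx)-R(U_tx,w_t)\big)w_t,& n\ge2,\\[2pt]
q\,e^{-6it}\,\bar x,& n=1.
\end{cases}
$$

*(b) Suppose $u_\varepsilon(T_\varepsilon)=u_\varepsilon(0)s_\varepsilon$, where $s_\varepsilon\in S$ and $T_\varepsilon\to m\pi$ for a positive integer $m$. Then $s_\varepsilon\to\operatorname{diag}(1,(-1)^mI,1)$.*

*Proof.* **Rescaling.** Put $\mathfrak n=\mathfrak g_{-2}\oplus\mathfrak g_{-1}$. For $Y$ in a small ball in $\mathfrak n$, let $\chi(Y)$ be the image of $u_0$ under the time-one flow of $\omega^{-1}(Y)$. The projection of $\chi$ to $M$ parametrizes a neighbourhood of $p$. Define
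$$\chi_\varepsilon(Y)=\chi(\operatorname{Ad}(\delta_\varepsilon)Y)\,\delta_\varepsilon,\qquad F_\varepsilon(Y,h)=\chi_\varepsilon(Y)h\quad(h\in P).$$
The maps $F_\varepsilon$ are diffeomorphisms onto an open subset of $\mathcal P$, and their domains exhaust $\mathfrak n\times P$. By (2),
$$\kappa_{\chi_\varepsilon(Y)}=\varepsilon^{l_0}\big(\kappa^0+o(1)\big)\tag{8}$$
locally uniformly in $Y$.

By equivariance, $r\mapsto\chi_\varepsilon(rY)$ is an integral curve of $\omega^{-1}(Y)$. For $Z\in\mathfrak n$, the function
$$v(r)=\omega\big(\partial_s|_{s=0}\,\chi_\varepsilon(r(Y+sZ))\big)$$
therefore satisfies
$$v'=Z-[Y,v]+\kappa_{\chi_\varepsilon(rY)}(Y,v),\qquad v(0)=0.$$
By (8), $v(1)$ converges to the value obtained with $\kappa=0$, which is its value for the Maurer–Cartan form of $G$.

Identify $\mathfrak n\times P$ with an open subset of $G$ by $(Y,h)\mapsto\exp(Y)h$. We have shown that $F_\varepsilon^*\omega$ converges locally uniformly to the Maurer–Cartan form. So the pullbacks of $\omega^{-1}(X)$ converge locally uniformly to the left-invariant field $X$.

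**The limit curve.** Put $\zeta=e^{it}\sin t$. Direct multiplication, using $2i\zeta=e^{2it}-1$, gives
$$
ge^{tX}=
\begin{pmatrix}e^{-it}&-iw^*&-ie^{-it}\\ w\sin t&I&w\cos t\\ \sin t&0&\cos t\end{pmatrix}
=e^{-it}
\begin{pmatrix}1&0&0\\ \zeta w&I&0\\ \zeta&i\bar\zeta w^*&1\end{pmatrix}
\begin{pmatrix}1&-ie^{it}w^*&-i\\0&U_t&w_t\\0&0&1\end{pmatrix}.
$$
Thus $ge^{tX}=\exp(Y(t))\,h(t)$ in $G$ for all $t$, where $Y(t)\in\mathfrak n$ and
$$h(t)=\exp\big((w_t)_+\big)\operatorname{diag}(1,U_t,1).$$
By Gronwall's inequality, $u_\varepsilon$ exists on $[0,L]$ for small $\varepsilon$, and
$$u_\varepsilon(t)=F_\varepsilon(Y_\varepsilon(t),h_\varepsilon(t)),\qquad (Y_\varepsilon,h_\varepsilon)\to(Y,h)\ \text{ uniformly on }[0,L].$$

**Proof of (a).** By (2) and (8), the asymptotic formula holds with $\Theta^0(t)x$ equal to the $y$-entry of
$$\operatorname{Ad}(h(t)^{-1})\,\kappa^0\big(\operatorname{Ad}(h(t))E,\ \operatorname{Ad}(h(t))x_-\big).$$
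Modulo $\mathfrak p$, the two arguments are $E+(w_t)_-$ and $(U_tx)_-$.

For $B\in\mathfrak{su}(n)$, the $y$-entry of $\operatorname{Ad}(h(t)^{-1})B$ is $U_t^{-1}Bw_t$. With (K2), this gives the formula for $n\ge2$. For $n=1$, (K3) gives $U_t^{-1}q\,\overline{U_tx}=qe^{-6it}\bar x$.

**Proof of (b).** Take $L>m\pi$. Since $F_\varepsilon$ is injective,
$$gs_\varepsilon=h_\varepsilon(T_\varepsilon)\longrightarrow h(m\pi)=g\operatorname{diag}(1,(-1)^mI,1).\qquad∎$$

## 5. Proof of Theorem B

The hypothesis holds for every contact line in $\mathcal N$, and the base points of these lines fill a neighbourhood of $p$. By (K4), it is enough to prove that $\kappa^0=0$ at $p$.

Let $\xi$ be a unit vector whose contact line lies in $\mathcal N$. Such vectors form a nonempty open subset of the unit sphere.

### 5.1. Small chains close after a fixed number of turns

By (6), $z_\varepsilon\in\mathcal N\cap Q\subset W_0$ for small $\varepsilon$. By Lemma 4, equation (7) converges on bounded intervals to $\ddot x+x=0$ in $\mathbb R^{2n}$. So for each fixed $k$, its $k$-th conjugate time tends to $\pi\lceil k/(2n)\rceil$.

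In particular, $z_\varepsilon\in W_+$ for all $\varepsilon$ in some interval $(0,\varepsilon_0)$. This curve lies in one component of $W_+$. By Proposition 3, some $\tau_k$ is a period function on that component.

Put $m=\lceil k/(2n)\rceil$, and let $T_\varepsilon$ be the $k$-th conjugate time of (7). It is smooth in $\varepsilon$ for small $\varepsilon>0$, because it is obtained from $\tau_k(z_\varepsilon)$ by a smooth change of time. We have
$$T_\varepsilon\to m\pi,\qquad u_\varepsilon(T_\varepsilon)=u_\varepsilon(0)s_\varepsilon,\qquad s_\varepsilon=(A_\varepsilon,V_\varepsilon)\in S.\tag{9}$$
By (5), the time-$T_\varepsilon$ solution operator of (7) is $\operatorname{Ad}(s_\varepsilon^{-1})|_{\mathfrak m}$.

Write $(x,y)$ as a column in $\mathbb R^2\otimes_{\mathbb R}\mathbb C^n$. Write the solution operator of (7) as
$$\begin{pmatrix}\cos t&\sin t\\-\sin t&\cos t\end{pmatrix}\Psi_\varepsilon(t).$$
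Then $\Psi_\varepsilon(0)=I$ and
$$\dot\Psi_\varepsilon=\big(N(t)\otimes\Theta_\varepsilon(t)\big)\Psi_\varepsilon,\qquad
N(t)=\begin{pmatrix}-\sin t\\ \cos t\end{pmatrix}\begin{pmatrix}\cos t&\sin t\end{pmatrix}.\tag{10}$$
By (3),
$$\Psi_\varepsilon(T_\varepsilon)=C_\varepsilon\otimes V_\varepsilon^{-1}\tag{11}$$
for some real $2\times2$ matrix $C_\varepsilon$. In particular, $\Psi_\varepsilon(T_\varepsilon)$ is complex linear.

### 5.2. The case $n\ge2$

By (10) and Lemma 4,
$$\Psi_\varepsilon(T_\varepsilon)=I+\varepsilon^2\int_0^{m\pi}N(t)\otimes\Theta^0(t)\,dt+o(\varepsilon^2).$$
The integral is therefore complex linear. So is its lower left block, $\int_0^{m\pi}\cos^2t\;\Theta^0(t)\,dt$.

The antilinear part of $\Theta^0(t)$ is $x\mapsto U_t^{-1}R(w_t,U_tx)w_t$. For $\eta\in\xi^\perp$ we have
$$\eta^*U_t^{-1}R(w_t,U_t\eta)w_t=2e^{2it}\,\eta^*R(\xi,\eta)\xi .$$
Since $\int_0^{m\pi}2e^{2it}\cos^2t\,dt=m\pi/2\neq0$, we obtain
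$$\eta^*R(\xi,\eta)\xi=0\qquad\text{for all }\eta\in\xi^\perp.$$
This holds for an open set of unit vectors $\xi$. The manifold of pairs $(\xi,\eta)$ with $|\xi|=1$ and $\eta\perp\xi$ is connected, so by real analyticity it holds for all such pairs.

Regard $\eta^*R(\xi,\eta)\xi$ as a complex polynomial in the $2n$ variables $(\xi,\bar\eta)$. It vanishes on the irreducible quadric $\sum\xi_j\bar\eta_j=0$, so it is divisible by this quadratic form. It is also harmonic for the same form, because $R$ is trace-free. A harmonic polynomial divisible by the quadratic form is zero. Polarizing with the symmetries in (K2) gives $R=0$.

### 5.3. The case $n=1$

We first show that the phase $V_\varepsilon\in U(1)$ is independent of $\varepsilon$.

We have $\sigma(\partial_tu_\varepsilon)=\lambda(X)=0$. By Lemma 1, $\partial_tu_\varepsilon$ lies in the kernel of $d\sigma$. Hence $\sigma(\partial_\varepsilon u_\varepsilon(t))$ is independent of $t$. Differentiating the middle equation of (9) in $\varepsilon$ gives
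$$\omega(\partial_\varepsilon u_\varepsilon)\big|_{t=T_\varepsilon}+(\partial_\varepsilon T_\varepsilon)X
=\operatorname{Ad}(s_\varepsilon^{-1})\,\omega(\partial_\varepsilon u_\varepsilon)\big|_{t=0}+s_\varepsilon^{-1}\partial_\varepsilon s_\varepsilon .$$
Applying the $\operatorname{Ad}(S)$-invariant functional $\lambda$, we get $\lambda(s_\varepsilon^{-1}\partial_\varepsilon s_\varepsilon)=0$. So $V_\varepsilon$ is constant, and Lemma 4(b) shows that $V_\varepsilon=(-1)^m$.

By (11), $\Psi_\varepsilon(T_\varepsilon)$ is therefore a *real* $2\times2$ matrix acting on $\mathbb C^2$.

By (K3) and Lemma 4,
$$\Theta_\varepsilon(t)x=q_\varepsilon(t)\bar x,\qquad q_\varepsilon(t)=\varepsilon^4\big(qe^{-6it}+o(1)\big).$$
In the iterated-integral series for (10), the odd terms are antilinear and the even terms are linear. Taking the linear part gives
$$\Psi_\varepsilon(T_\varepsilon)=I+\iint_{0<s<t<T_\varepsilon}q_\varepsilon(t)\overline{q_\varepsilon(s)}\,N(t)N(s)\,ds\,dt+O(\varepsilon^{16}).$$
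We have $\operatorname{tr}\big(N(t)N(s)\big)=-\sin^2(t-s)$. Take the imaginary part of the trace, divide by $\varepsilon^8$, and let $\varepsilon\to0$. The result is
$$0=|q|^2\int_0^{m\pi}(m\pi-r)\sin6r\,\sin^2r\,dr.$$
To evaluate the integral, use
$$\sin6r\,\sin^2r=\tfrac12\sin6r-\tfrac14\sin8r-\tfrac14\sin4r,\qquad
\int_0^{m\pi}(m\pi-r)\sin jr\,dr=\frac{m\pi}{j}$$
for positive integers $j$. The integral equals
$$m\pi\left(\frac1{12}-\frac1{32}-\frac1{16}\right)=-\frac{m\pi}{96}\ne0 .$$
Hence $q=0$. This proves Theorem B. ∎

## 6. Proof of Theorem A

We use the following standard facts about the sphere [BS, Go].

* The chains of $\mathbb S$ are the circles cut out by complex lines. Any two distinct points lie on exactly one of them.
* We have $\mathbb S\setminus\{\infty\}=\mathcal H$. The chains through $\infty$ become the vertical lines $\{z\}\times\mathbb R$. The stabilizer of $\infty$ in $G$ is $\mathcal H\rtimes(U(n)\times\mathbb R_+)$.
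* Each element of $G$ is elliptic, parabolic or loxodromic. An elliptic element generates a relatively compact group. A parabolic element has one fixed point in $\mathbb S$, to which all its orbits converge in both directions. A loxodromic element has two fixed points, which are the forward and backward limits of every other orbit.
* The universal cover of a spherical CR manifold has a developing map to $\mathbb S$. This is a local CR diffeomorphism, equivariant for a holonomy homomorphism from the deck group to $G$.

The manifolds listed in Theorem A have only closed chains. Indeed, the chains of $\mathbb S$ and the nonvertical chains of $\mathcal H$ are circles, and a vertical translation closes up every vertical line.

Conversely, suppose all chains of $M$ are closed, so that $W_0=Q$. By Theorem B, $M$ is spherical. Let $D:\widetilde M\to\mathbb S$ be the developing map, $\Gamma$ the countable deck group, and $\operatorname{hol}:\Gamma\to G$ the holonomy. Let $\widetilde Q$ be the space of transverse lines of $\widetilde M$, and lift the flow $\phi_t$ to it.

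Each leaf in $\widetilde Q$ maps by a local diffeomorphism into a chain $C\subset\mathbb S$. Call the leaf *full* if this map is bijective, and *short* if it is injective but not onto.

### Step 1. Short chains

A short leaf develops onto an open arc $I\subsetneq C$. It covers a closed leaf in $Q$, so some $\gamma\in\Gamma$ translates it along itself. The forward and backward iterates of $\operatorname{hol}(\gamma)$ then push each point of $I$ to the ends of $I$.

Every point is recurrent under an elliptic element, so $\operatorname{hol}(\gamma)$ is not elliptic. Thus one of the following holds:

* **(L)** $\operatorname{hol}(\gamma)$ is loxodromic, and $C$ is the chain through its two fixed points.
* **(P)** $\operatorname{hol}(\gamma)$ is parabolic with fixed point $a\in C$, and $I=C\setminus\{a\}$.

The non-elliptic elements of $\operatorname{hol}(\Gamma)$ have countably many fixed points in total. A short chain through $x\in\widetilde M$ develops into the circle joining $D(x)$ to one of these points other than $D(x)$. Hence the set $E_x\subset\widetilde Q_x\cong\mathbb C^n$ of short directions at $x$ is countable.

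### Step 2. Every other chain is full

On $\mathbb S$, a flow line of $X$ goes once around its chain in time $\pi$, and the Jacobi equation is $\ddot x+x=0$. So conjugate points in $\widetilde M$ occur exactly when the developed chain completes a turn. The union of the leaves that are not short is therefore the preimage $\widetilde W_+$ of $W_+$. This set is open, so $E_x$ is closed.

The map $z\mapsto\phi_{\tau_1(z)}z$ is continuous on $\widetilde W_+$, and it does not change the image of $z$ under $D$. Since $D$ induces a local diffeomorphism on spaces of transverse lines, the fixed set of this map is open and closed in $\widetilde W_+$. This fixed set is the union of the full leaves.

The set $\mathbb C^n\setminus E_x$ is connected, because $E_x$ is countable. It contains a full direction, because arbitrarily small chains pass through $D(x)$. Hence all its directions are full.

### Step 3. The developing map is injective

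Let $\Omega_x\subset\mathbb S$ be the union of the developed full chains through $x$, with the point $D(x)$ removed. Placing $D(x)$ at $\infty$ identifies $\Omega_x$ with $(\mathbb C^n\setminus E_x)\times\mathbb R$, so it is open. Lifting along these chains gives a continuous section $s_x:\Omega_x\to\widetilde M$ of $D$.

The complement of $\Omega_x$ is closed and lies in countably many smooth circles. Since $\dim\mathbb S\ge3$, removing finitely many such sets from a connected open subset of $\mathbb S$ leaves a connected dense subset. We also use that two continuous sections of $D$ over a connected set coincide if they agree at one point.

Let $V\ni x$ be a connected open set on which $D$ is injective. The sections $s_x$ and $(D|_V)^{-1}$ agree on a full chain near $D(x)$. Hence
$$s_x=(D|_V)^{-1}\quad\text{on }D(V)\cap\Omega_x.\tag{12}$$
For $x,y\in V$, it follows that
$$s_x=s_y\quad\text{on }\Omega_x\cap\Omega_y.\tag{13}$$
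By density, (13) is a transitive relation between $x$ and $y$. Since $\widetilde M$ is connected, it holds for all $x,y$.

Suppose $D(x)=D(y)$. Choose $a_j\in\Omega_x\cap\Omega_y$ converging to this point. By (12), $s_x(a_j)\to x$ and $s_y(a_j)\to y$. By (13), $x=y$.

### Step 4. The image omits at most one point

We may now write $M=\Omega/\Gamma$, with $\Omega\subset\mathbb S$ open and $\Gamma\subset G$. Put $\Lambda=\mathbb S\setminus\Omega$.

If $\Lambda$ is empty, then $\Gamma$ is finite, and so it is conjugate into the maximal compact subgroup $U(n+1)$. This is case 1.

Otherwise, choose $x\in\Omega$ outside the countably many chains that join the two fixed points of a loxodromic element of $\Gamma$. For $a\in\Lambda$, let $C$ be the chain of $\mathbb S$ through $x$ and $a$. The component of $C\cap\Omega$ containing $x$ is short, and it cannot be of type (L). By (P), $a$ is the fixed point of a parabolic element of $\Gamma$.

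Thus $\Lambda$ is countable and compact, so it has an isolated point $a$. Let $\gamma\in\Gamma$ be a parabolic element fixing $a$. If $\Lambda$ had another point $a'$, then the points $\gamma^ja'\in\Lambda\setminus\{a\}$ would converge to $a$. This is impossible, so $\Lambda=\{a\}$ and $\Omega=\mathcal H$.

A Heisenberg similarity with dilation factor different from $1$ has a fixed point in $\mathcal H$. Since $\Gamma$ acts freely and properly discontinuously, it is a discrete subgroup of $\mathcal H\rtimes U(n)$.

Finally, $\Gamma$ acts affinely on the space $\mathbb C^n$ of vertical lines. Each vertical line closes in $M$, so it is preserved by a nontrivial element of $\Gamma$. The space $\mathbb C^n$ is not a countable union of proper affine subspaces. Hence some nontrivial element preserves every vertical line, and such an element is a vertical translation. This is case 2. ∎
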